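\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The uniqueness threshold for $p$-Laplace systems\\ with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
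\maketitle

\begin{abstract}
We determine the exact integrability of the data under which the Dirichlet problem for the $p$-Laplace system in $\BR^n$, $1<p<n$, $p\ne2$, is uniquely solvable. We find an explicit exponent $q_*>1$, smaller than the exponent of the energy theory, such that the renormalized solution is unique for all data in $L^{q_*}$. This remains true for a corresponding class of measures and in the presence of a monotone lower order term. If the system has at least two equations and $1\le q<q_*$, then for a dense set of data in $L^q$ there is a continuum of solutions. Each of them is a limit of weak solutions whose data converge strongly in $L^q$. In particular, the uniqueness theorem for scalar equations with $L^1$ data does not extend to systems, for any notion of solution that is stable under approximation of the data.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\BR^n$, $n\ge2$, be a bounded open set and let $F:\Omega\times\BR^N\to\BR^N$ be a Carath\'eodory function. Let $\mu$ be a bounded $\BR^N$-valued measure on $\Omega$ which is smooth, that is, vanishes on sets of zero $p$-capacity. This paper is concerned with uniqueness of solutions of the system
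\begin{equation}\label{eq1.1}
-\Delta_pu=F(x,u)+\mu\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\end{equation}
where $\Delta_pu=\dv(|Du|^{p-2}Du)$ and $|Du|$ is the Euclidean norm of the matrix $Du$.

A basic task in the theory of equations with measure data is to find a notion of solution for which both existence and uniqueness hold. Distributional solutions are not suitable. This was shown by Serrin \cite{Se} for linear operators with measurable coefficients and by Colombo and Tione \cite{CT} for the $p$-Laplacian. For linear equations the remedy is Stampacchia's duality method \cite{St}. For scalar nonlinear equations and smooth measures the problem is also settled: entropy and renormalized solutions exist and are unique, and for $L^1$ data they coincide with the solutions obtained as limits of approximations \cite{Betal,BGO,Da,DMOP}. On measures which are not smooth we refer to \cite{DMOP,PV,BBEZ}.

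For systems, Klimsiak \cite{Kl} replaces $\Delta_p$ in (\ref{eq1.1}) by the generator of a Markov process, acting on each component. Under a compactness assumption on the resolvent he proves existence when $F$ satisfies a sign condition, and he proves uniqueness when $F$ is monotone. Thus, when the principal part is linear and diagonal, systems with smooth measure data are as well posed as equations. The uniqueness proof applies the Tanaka--Meyer formula to $|u-v|$, which in analytic terms means testing with $(u-v)/|u-v|$. For $p\neq2$ this test function is no longer compatible with the operator.

Existence of solutions of the $p$-Laplace system with measure data was proved by Fuchs and Reuling \cite{FR} and by Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM1,DHM2}. There is now a refined regularity theory for solutions obtained by approximation (see \cite{KM,CM}). Uniqueness is known for $p=n$ (see \cite{DHM3,GIS}), and it follows from monotonicity if $\mu\in W^{-1,p'}$, in particular if $p>n$. In \cite{GIS} it is extended to grand Sobolev spaces, which are slightly larger than the energy space. For $1<p<n$, $p\ne2$, the energy theory covers $\mu\in L^q$ with $q\ge(p^*)'$, where $p^*=np/(n-p)$. To our knowledge it was not known whether the limit of approximations is unique for $L^q$ data with $1\le q<(p^*)'$.

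We answer this question for every $q$. Throughout the paper $1<p<n$, $p\neq2$, and
\begin{equation}\label{eq1.2}
\lambda=\Big(\frac{\sqrt{p-1}-1}{\sqrt{p-1}+1}\Big)^2,\qquad q_*=\frac{n(p-1+\lambda)}{n(p-1)+p\lambda}.
\end{equation}
Note that $0<\lambda<1$ and $1<q_*<(p^*)'$. The formula gives $q_*=1$ precisely in the excluded cases $p=2$ and $p=n$. Our main result says that if $N\ge2$ and $F=0$, then
\begin{equation}\label{eq1.3}
\mbox{(\ref{eq1.1}) has exactly one solution for every $\mu\in L^q(\Omega;\BR^N)$}\quad\mbox{iff}\quad q\ge q_*.
\end{equation}
Here a solution is a renormalized solution, defined as in the scalar case. However, (\ref{eq1.3}) does not depend on this choice, because it is equally true for limits of approximations (Corollary \ref{cor6.1}).

In Section \ref{sec2} we define solutions and prove a comparison inequality and a compactness property. In Section \ref{sec3} we deduce existence under a sign condition on $F$, and the positive part of (\ref{eq1.3}). Theorem \ref{th3.2} gives uniqueness for monotone $F$ and for all measures satisfying a certain trace inequality. The idea is to test with $|u-v|^{\lambda-1}(u-v)$. The number $\lambda$ is the least exponent for which this test function is compatible with the operator. The underlying comparison of angles is familiar from the theory of $L^s$-dissipative linear operators (see \cite{CiM,CD}).

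The main work, done in Sections \ref{sec4} and \ref{sec5}, is to show that this simple argument is optimal. Theorem \ref{th5.2} says that for every $q<q_*$ there is a point singularity in $L^q$ such that any datum having this singularity, and bounded elsewhere, admits a continuum of solutions. The proof has three parts.

First we write down a linear system with an explicit singular solution. It is an example of De Giorgi's type \cite{DG}, but it is built from two families of one-dimensional conductors running along spirals of opposite orientation. Each conductor has only the anisotropy $p-1$ which is present in the linearized $p$-Laplacian.

Next we show that this system is a limit, in the sense of homogenization, of linearizations of $\Delta_p$ at smooth self-similar maps. One of these linearizations inherits a singular solution. Lamination is a standard tool in the theory of composites \cite{Ta,MC}, and it was used to produce extremal exponents for scalar linear equations in \cite{Fa}. In our problem it is available because the right-hand side is at our disposal, so that the map at which we linearize may oscillate freely.

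Finally, Floquet theory (see \cite{Ku}) and the implicit function theorem turn the singular solution of the linearized system into a curve of solutions of the nonlinear one. In Section \ref{sec6} we collect some consequences.

\section{Solutions and their compactness}\label{sec2}

\subsection{Definition of a solution}

We write $\langle\cdot,\cdot\rangle$ for the Euclidean scalar product of vectors or matrices. For $\xi,\zeta\in\BR^{N\times n}$ put
\[
\sigma(\xi)=|\xi|^{p-2}\xi,\qquad V(\xi)=|\xi|^{(p-2)/2}\xi,\qquad J(\xi,\zeta)=\langle\sigma(\xi)-\sigma(\zeta),\xi-\zeta\rangle.
\]
It is well known that, with constants depending only on $p$,
\begin{equation}\label{eq2.1}
J(\xi,\zeta)\asymp|V(\xi)-V(\zeta)|^2\asymp(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2.
\end{equation}
For $\zeta\ne0$ the derivative $\sigma'(\zeta)$ is the symmetric operator with quadratic form
\begin{equation}\label{eq2.2}
\langle\sigma'(\zeta)\xi,\xi\rangle=|\zeta|^{p-2}\Big(|\xi|^2+(p-2)\frac{\langle\zeta,\xi\rangle^2}{|\zeta|^2}\Big).
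\end{equation}

By $\cp$ we denote the $p$-capacity relative to $\Omega$. Sobolev functions are identified with their quasi-continuous versions. We put $\eta(t)=\min\{1,(2-t)^+\}$ and $T_k(y)=y\min\{1,k/|y|\}$ for $y\in\BR^N$. If $u:\Omega\to\BR^N$ is measurable and $T_k(u)\in W^{1,p}_0$ for all $k>0$, then $Du$ is defined by $Du=DT_k(u)$ on $\{|u|<k\}$, and we set
\[
E_u(k)=\int_{\{|u|<k\}}|Du|^p\,dx.
\]

We use the following hypotheses, which are modelled on those of \cite{Kl}.
\begin{enumerate}
\item[(H1)] $\mu$ is a bounded smooth $\BR^N$-valued measure,
\item[(H2)] $F$ is a Carath\'eodory function and $\sup_{|y|\le k}|F(\cdot,y)|\in L^1(\Omega)$ for every $k>0$,
\item[(H3)] $\langle F(x,y),y\rangle\le G(x)|y|$ for some nonnegative $G\in L^1(\Omega)$,
\item[(H4)] $\langle F(x,y)-F(x,y'),y-y'\rangle\le0$ for all $x,y,y'$.
\end{enumerate}
Hypotheses (H1)--(H3) are in force in this section, and we write $\beta=G\,dx+|\mu|$.

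\begin{definition}
A measurable function $u:\Omega\to\BR^N$ is a solution of (\ref{eq1.1}) if
\begin{enumerate}
\item[(a)] $T_k(u)\in W^{1,p}_0(\Omega;\BR^N)$ for every $k>0$,
\item[(b)] $E_u(k)/k\to0$ as $k\to\infty$,
\item[(c)] for every bounded $\varphi\in W^{1,p}_0(\Omega;\BR^N)$ which vanishes a.e.\ on $\{|u|>k\}$ for some $k$,
\[
\int\langle\sigma(Du),D\varphi\rangle\,dx=\int\langle F(x,u),\varphi\rangle\,dx+\int\langle\varphi,d\mu\rangle.
\]
\end{enumerate}
\end{definition}

Since $\cp(\{|u|\ge k\})\le k^{-p}E_u(k)$, a solution has a quasi-continuous version which is finite quasi-everywhere, and hence $\beta$-a.e. If $F$ is bounded and $|\mu|\in W^{-1,p'}$, then every weak solution $u\in W^{1,p}_0$ is a solution in the above sense.

\begin{lemma}\label{lm2.1}
If $u$ is a solution of \mbox{\rm(\ref{eq1.1})}, then
\begin{equation}\label{eq2.3}
E_u(k)\le\int\min\{|u|,k\}\,d\beta,\qquad k>0.
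\end{equation}
Moreover, $\|DT_k(u)\|_p^p\le Ck\beta(\Omega)$ and $\cp(\{|u|\ge k\})+|\{|u|\ge k\}|\le Ck^{1-p}\beta(\Omega)$.
\end{lemma}
\begin{proof}
On $\{|u|>k\}$ we have $DT_k(u)=k|u|^{-1}\Pi Du$, where $\Pi$ is the orthogonal projection onto $u^\perp$. Hence $\langle\sigma(Du),DT_k(u)\rangle\ge0$. Taking $\varphi=\eta(|u|/K)T_k(u)$ with $K>k$ in (c) and using (H3) we get
\[
E_u(k)\le\int\min\{|u|,k\}\,d\beta+\frac kKE_u(2K).
\]
Letting $K\to\infty$ gives (\ref{eq2.3}), and in particular $E_u(k)\le k\beta(\Omega)$. The other estimates follow from $\|DT_k(u)\|_p^p\le E_u(k)+\sum_{i\ge0}2^{-ip}E_u(2^{i+1}k)$ and Poincar\'e's inequality.
\end{proof}

\begin{remark}\label{rem2.2}
By Sobolev's inequality, $|\{|u|\ge k\}|\le Ck^{-n(p-1)/(n-p)}$. H\"older's inequality on the sets $\{2^i\le|u|<2^{i+1}\}$ then bounds $\sigma(Du)$ in $L^t$ for $t<n/(n-1)$, in terms of $\beta(\Omega)$. If $F=0$, we may test with $\eta(|u|/K)\varphi$, $\varphi\in C_c^\infty$, and let $K\to\infty$. So in this case every solution satisfies (\ref{eq1.1}) in the sense of distributions.
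\end{remark}

\subsection{A comparison inequality}

It follows from (\ref{eq1.2}) that
\begin{equation}\label{eq2.4}
\frac{|p-2|}{p}=\frac{2\sqrt\lambda}{1+\lambda},\qquad\Big(\frac{p-2}p\Big)^2+\Big(\frac{1-\lambda}{1+\lambda}\Big)^2=1.
\end{equation}

\begin{lemma}\label{lm2.3}
Let $S$ be a symmetric $N\times N$ matrix with eigenvalues in $[\lambda,1]$. Then $\langle\sigma(\xi)-\sigma(\zeta),S(\xi-\zeta)\rangle\ge0$ for all $\xi,\zeta\in\BR^{N\times n}$.
\end{lemma}
\begin{proof}
If $A$ is a symmetric operator with spectrum in $[m_1,m_2]\subset(0,\infty)$, then $|Ay-\frac{m_1+m_2}2y|\le\frac{m_2-m_1}2|y|$. So the angle between $y\neq0$ and $Ay$ is at most $\arcsin\frac{m_2-m_1}{m_2+m_1}$. Let $y=\xi-\zeta\ne0$. Then $\sigma(\xi)-\sigma(\zeta)=Ay$ with $A=\int_0^1\sigma'(\zeta+ty)\,dt$. By (\ref{eq2.2}), the spectrum of $A$ lies between $m$ and $(p-1)m$, where $m=\int_0^1|\zeta+ty|^{p-2}dt<\infty$. Hence the angle between $y$ and $Ay$ is at most $\arcsin\frac{|p-2|}p$. The angle between $y$ and $Sy$ is at most $\arcsin\frac{1-\lambda}{1+\lambda}$. By (\ref{eq2.4}), these two bounds add up to $\pi/2$.
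\end{proof}

For $\delta>0$ put $\Theta_\delta(y)=y\min\{1,(|y|/\delta)^{\lambda-1}\}$.

\begin{lemma}\label{lm2.4}
Let $u,v$ be solutions with data $(F,\mu)$ and $(\tilde F,\tilde\mu)$, respectively. Let $w=u-v$, $m=|u|+|v|$ and $\varphi=\eta(m/k)\Theta_\delta(w)$. Then $|\varphi|\le\delta^{1-\lambda}(2k)^\lambda$ and
\begin{align}\label{eq2.5}
\int_{\{|w|<\delta,\,m<k\}}J(Du,Dv)\,dx&\le\int\langle F(x,u)-\tilde F(x,v),\varphi\rangle\,dx+\int\langle\varphi,d(\mu-\tilde\mu)\rangle\nonumber\\
&\quad+C\delta^{1-\lambda}k^{\lambda-1}\big(E_u(2k)+E_v(2k)\big).
\end{align}
\end{lemma}
\begin{proof}
The function $\varphi$ is a Lipschitz function of $(T_{2k}(u),T_{2k}(v))$ and vanishes on $\{m\ge2k\}$. So it is admissible in both equations. The bound on $\varphi$ follows from $|\Theta_\delta(y)|\le\delta^{1-\lambda}|y|^\lambda$.

Put $X=\sigma(Du)-\sigma(Dv)$. On $\{|w|\le\delta\}$ we have $\langle X,D\Theta_\delta(w)\rangle=J(Du,Dv)$ a.e. On $\{|w|>\delta\}$,
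\[
D\Theta_\delta(w)=\Big(\frac{|w|}\delta\Big)^{\lambda-1}\Big(I-(1-\lambda)\frac{w\otimes w}{|w|^2}\Big)Dw,
\]
so $\langle X,D\Theta_\delta(w)\rangle\ge0$ by Lemma \ref{lm2.3}. Finally,
\[
\int|X||\Theta_\delta(w)||\nabla\eta(m/k)|\,dx\le C\delta^{1-\lambda}k^{\lambda-1}\int_{\{m<2k\}}(|Du|^p+|Dv|^p)\,dx.
\]
Subtracting the two equations gives (\ref{eq2.5}).
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{pr2.5}
Let $(F_j,\mu_j)$ and $(F,\mu)$ satisfy \mbox{\rm(H1)--(H3)} with the same $G$. Assume that $|\mu_j-\mu|(\Omega)\to0$, $|F_j|\le|F|$, and $F_j(x,y_j)\to F(x,y)$ whenever $y_j\to y$. If $u_j$ is a solution with data $(F_j,\mu_j)$, then along a subsequence $u_j\to u$ and $Du_j\to Du$ a.e., where $u$ is a solution of \mbox{\rm(\ref{eq1.1})}.
\end{proposition}
\begin{proof}
By Lemma \ref{lm2.1} and Rellich's theorem we may assume that $u_j\to u$ a.e.\ and $T_k(u_j)\to T_k(u)$ weakly in $W^{1,p}_0$ for every $k$. Apply Lemma \ref{lm2.4} to $u_i,u_j$. By (H2), the right-hand side of (\ref{eq2.5}) is at most $C(k)\delta^{1-\lambda}$. For $\varepsilon,L>0$ the set $\{|Du_i-Du_j|>\varepsilon\}$ is contained in the union of
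\[
\{m\ge k\},\quad\{m<k,\ |Du_i|+|Du_j|>L\},\quad\{|w|\ge\delta\},\quad\{m<k,\ |w|<\delta,\ J\ge c(\varepsilon,L)\},
\]
where $c(\varepsilon,L)>0$. Choosing successively $k$, $L$, $\delta$ and then $i,j$ large, we see that $\{Du_j\}$ is a Cauchy sequence in measure. By the weak convergence of the truncations its limit is $Du$. We pass to a subsequence converging a.e.

Let $\beta_j=G\,dx+|\mu_j|$. The measure $\beta$ is finite and smooth, so it is small on sets of small capacity. Hence, by Lemma \ref{lm2.1},
\[
\omega(l):=\limsup_j\beta_j(\{|u_j|>l\})\to0\quad\mbox{as }l\to\infty.
\]
By (\ref{eq2.3}), $\limsup_jE_{u_j}(K)/K\le l\beta(\Omega)/K+\omega(l)$ for every $l$. Therefore
\begin{equation}\label{eq2.6}
\lim_{K\to\infty}\limsup_jE_{u_j}(K)/K=0,
\end{equation}
and (b) follows from Fatou's lemma.

Let $\varphi$ and $k$ be as in (c), and let $K>k$. We test the $j$-th equation with $\eta_j\varphi$, where $\eta_j=\eta(|u_j|/K)$. The fields $\eta_j\sigma(Du_j)$ are bounded in $L^{p'}$ and converge a.e., hence weakly. Since $\varphi$ and $D\varphi$ vanish a.e.\ on $\{|u|>k\}$, we get
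\[
\int\eta_j\langle\sigma(Du_j),D\varphi\rangle\to\int\langle\sigma(Du),D\varphi\rangle,\qquad\int\eta_j\langle F_j(x,u_j),\varphi\rangle\to\int\langle F(x,u),\varphi\rangle,
\]
the latter by dominated convergence. The term containing $\nabla\eta_j$ is bounded by $\|\varphi\|_\infty E_{u_j}(2K)/K$. Furthermore,
\[
\limsup_j\Big|\int\eta_j\langle\varphi,d\mu_j\rangle-\int\langle\varphi,d\mu\rangle\Big|\le\|\varphi\|_\infty\,\omega(K).
\]
Letting $K\to\infty$ and using (\ref{eq2.6}) we obtain (c).
\end{proof}

\section{Existence and uniqueness for systems with measure data}\label{sec3}

For $F=0$ the existence of distributional solutions is contained in \cite{DHM1,DHM2}. The following version follows at once from Proposition \ref{pr2.5}.

\begin{theorem}\label{th3.1}
Under \mbox{\rm(H1)--(H3)} there exists a solution of \mbox{\rm(\ref{eq1.1})}.
\end{theorem}
\begin{proof}
By \cite{DM}, every nonnegative bounded smooth measure has a density with respect to some nonnegative measure in $W^{-1,p'}$. Let $h$ be such a density of $|\mu|$. Put $\mu_j=\mathbf 1_{\{h\le j\}}\mu$ and $F_j=jF/\max\{j,|F|\}$. Then $|\mu_j|\in W^{-1,p'}$ and $F_j$ is bounded. The map $v\mapsto(-\Delta_p)^{-1}(F_j(\cdot,v)+\mu_j)$ is continuous on $L^p$ and its range is bounded in $W^{1,p}_0$. By Schauder's theorem it has a fixed point $u_j$. Now apply Proposition \ref{pr2.5}.
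\end{proof}

\begin{definition}
Let $0<r\le1$. A bounded smooth measure $\mu$ belongs to the class $\MM_r$ if there is $C$ such that
\[
\int|\varphi|^r\,d|\mu|\le C\|\nabla\varphi\|_p^r,\qquad\varphi\in W^{1,p}_0(\Omega).
\]
\end{definition}

The condition $\mu\in\MM_1$ means that $|\mu|$ has finite energy. By the H\"older and Sobolev inequalities, $L^q\subset\MM_r$ if $q\ge(p^*/r)'$. Put
\begin{equation}\label{eq3.1}
r_*=\frac{p\lambda}{p-1+\lambda}\in(0,1).\qquad\mbox{Then}\quad q_*=(p^*/r_*)'.
\end{equation}

\begin{theorem}\label{th3.2}
Assume \mbox{\rm(H1), (H2), (H4)}. If $\mu$ and $F(\cdot,0)$ belong to $\MM_{r_*}$, in particular if they belong to $L^{q_*}$, then \mbox{\rm(\ref{eq1.1})} has exactly one solution.
\end{theorem}
\begin{proof}
Hypothesis (H3) holds with $G=|F(\cdot,0)|$. Thus a solution exists, and $\beta\in\MM_{r_*}$.

Step 1. We show that every solution $u$ satisfies
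\begin{equation}\label{eq3.2}
k^{\lambda-1}E_u(k)\to0\quad\mbox{as }k\to\infty.
\end{equation}
Let $g=\min\{|u|,K\}$. For $0<t<K$ we have $t^{\lambda-1}=K^{\lambda-1}+(1-\lambda)\int_t^Kk^{\lambda-2}dk$. Hence, by (\ref{eq2.3}) and Fubini's theorem,
\begin{align*}
\int_{\{0<|u|<K\}}|u|^{\lambda-1}|Du|^p\,dx&\le K^{\lambda-1}E_u(K)+(1-\lambda)\int_0^Kk^{\lambda-2}E_u(k)\,dk\\
&\le\int\Big(K^{\lambda-1}g+(1-\lambda)\int_0^Kk^{\lambda-2}\min\{g,k\}\,dk\Big)d\beta=\frac1\lambda\int g^\lambda\,d\beta.
\end{align*}
Put $\alpha=(p-1+\lambda)/p$, so that $p(\alpha-1)=\lambda-1$ and $\alpha r_*=\lambda$. By the above estimate, the functions $(g+\varepsilon)^\alpha-\varepsilon^\alpha$ are bounded in $W^{1,p}_0$. Thus $g^\alpha\in W^{1,p}_0$ and
\[
\|\nabla g^\alpha\|_p^p\le\frac1\lambda\int g^\lambda\,d\beta\le C\|\nabla g^\alpha\|_p^{r_*}.
\]
Since $r_*<p$, all three terms are bounded independently of $K$. Therefore $\int|u|^\lambda d\beta<\infty$. As $k^{\lambda-1}\min\{|u|,k\}\le|u|^\lambda$, (\ref{eq3.2}) follows from (\ref{eq2.3}) by dominated convergence.

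Step 2. Let $u,v$ be two solutions. The function $\varphi$ of Lemma \ref{lm2.4} is a nonnegative multiple of $u-v$. So, by (H4), the first integral on the right-hand side of (\ref{eq2.5}) is nonpositive, and the second one is zero. Letting $k\to\infty$ and using (\ref{eq3.2}), we get $J(Du,Dv)=0$ a.e.\ on $\{|u-v|<\delta\}$ for every $\delta$. Thus $Du=Dv$ a.e. Consequently, the function $\eta(m/k)\min\{|u-v|,1\}\in W^{1,p}_0$ has gradient bounded by $|\nabla\eta(m/k)|$, which tends to zero in $L^p$. By Poincar\'e's inequality, $u=v$.
\end{proof}

\section{Linearized systems with singular solutions}\label{sec4}

In this section $N=2$. We fix $q\in[1,q_*)$. Since $n/q_*=p+(p-1)(n-p)/(p-1+\lambda)$, we can choose $\gamma$ such that
\begin{equation}\label{eq4.1}
\gamma>\frac{n-p}{p-1+\lambda},\qquad q\big((p-1)\gamma+p\big)<n.
\end{equation}
Put $\kappa=n-p-(p-2)\gamma$. Then (\ref{eq4.1}) implies that
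\begin{equation}\label{eq4.2}
0<\frac\kappa2<\frac\kappa{1+\lambda}<\gamma<\kappa,\qquad\kappa+2-n=-(p-2)(\gamma+1).
\end{equation}

\subsection{Floquet exponents}

A function $\phi$ on $\BR^n\setminus\{0\}$ is called periodic if $\phi(x/e)=\phi(x)$. It is determined by its values on $\RR=\{1<|x|<e\}$. By a field we mean a periodic measurable function $A$ whose values are symmetric operators on $\BR^{2\times n}$ with spectra in a fixed compact subset of $(0,\infty)$. A sequence of fields is uniformly elliptic if this compact set can be chosen to be the same for all its terms. We identify a symmetric operator $A$ with the quadratic form $A[\xi]=\langle A\xi,\xi\rangle$. For a field $A$ and $z\in\BC$ put
\[
L_A\psi=\dv\big(|x|^{\kappa+2-n}A(x)D\psi\big),\qquad P_A(z)\phi=-|x|^{n-\kappa+z}L_A(|x|^{-z}\phi).
\]
Let $H^m_{\rm per}$ be the space of periodic $\BC^2$-valued functions of class $H^m_{\rm loc}$. We regard $P_A(z)$ as the operator from $H^1_{\rm per}$ to its antidual $H^{-1}_{\rm per}$ given by the form
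\[
\int_\RR\big\langle A\,(|x|D\phi-z\phi\otimes\theta),\ |x|D\bar\varphi+(z-\kappa)\bar\varphi\otimes\theta\big\rangle\frac{dx}{|x|^n},\qquad\theta=\frac x{|x|},
\]
where $\langle\cdot,\cdot\rangle$ is extended bilinearly. For $z=\kappa/2$ this form is coercive, because periodicity gives
\[
\int_\RR\Big||x|D\phi-\frac\kappa2\phi\otimes\theta\Big|^2\frac{dx}{|x|^n}=\int_\RR\Big(|x|^2|D\phi|^2+\frac{\kappa^2}4|\phi|^2\Big)\frac{dx}{|x|^n}.
\]
The difference $P_A(z)-P_A(\kappa/2)$ is compact and polynomial in $z$. Hence $P_A(z)$ is a Fredholm operator of index zero. By the analytic Fredholm theorem, the set $\Sigma(A)$ of those $z$ for which it is not invertible is discrete, and the inverse is holomorphic outside $\Sigma(A)$. Observe that $z\in\Sigma(A)$ iff $L_A(|x|^{-z}\phi)=0$ in $\BR^n\setminus\{0\}$ for some nonzero $\phi\in H^1_{\rm per}$.

\begin{definition}
A field $A$ is unstable if there is $z\in\Sigma(A)$ with $\kappa/2<\re z<\gamma$.
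\end{definition}

The inequality $\re z>\kappa/2$ says that the solution $|x|^{-z}\phi$ has infinite energy near the origin. The inequality $\re z<\gamma$ says that it is less singular than $|x|^{-\gamma}$.

Let $A',A''$ be positive definite forms, $t\in(0,1)$, and let $\omega\in\BR^n$ be a unit vector. The laminate of $A',A''$ with parameters $t,\omega$ is the positive definite form
\begin{equation}\label{eq4.3}
A[\xi]=\min_{y\in\BR^2}\Big(tA'[\xi+(1-t)y\otimes\omega]+(1-t)A''[\xi-ty\otimes\omega]\Big).
\end{equation}
We call a field simple if it is constant on each of finitely many disjoint open sets $O_i\subset\RR$ which cover $\RR$ up to a null set.

\begin{lemma}\label{lm4.1}
Let $A$ be an unstable field and let $\{A_k\}$ be a uniformly elliptic sequence of fields. Assume that one of the following conditions holds.
\begin{enumerate}
\item[\rm(i)] $A_k\to A$ a.e.
\item[\rm(ii)] $A$ is simple, and its value on $O_i$ is the laminate of $A_i',A_i''$ with parameters $t_i,\omega_i$. For $x\in O_i$, $A_k(x)=A_i'$ if the fractional part of $k\langle x,\omega_i\rangle$ is less than $t_i$, and $A_k(x)=A_i''$ otherwise.
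\end{enumerate}
Then $A_k$ is unstable for all large $k$.
\end{lemma}
\begin{proof}
Step 1. Suppose that $z_k\to z$, $\phi_k\to\phi$ weakly in $H^1_{\rm per}$, and $P_{A_k}(z_k)\phi_k\to g$ in $H^0_{\rm per}$. We claim that $P_A(z)\phi=g$. The functions $\psi_k=|x|^{-z_k}\phi_k$ converge weakly in $H^1_{\rm loc}$ to $\psi=|x|^{-z}\phi$, and $\dv(A_kD\psi_k)$ is bounded in $L^2_{\rm loc}$. It is enough to show that every weak limit point $Y$ of $A_kD\psi_k$ equals $AD\psi$. In case (i) this is clear.

In case (ii) we use Tartar's classical argument (see \cite{Ta}). Fix $O_i$ and $\xi$, and omit the index $i$. Let $\xi',\xi''$ be the arguments of $A',A''$ in (\ref{eq4.3}) at the minimizing $y$. Then
\[
(A'\xi'-A''\xi'')\omega=0,\qquad A\xi=tA'\xi'+(1-t)A''\xi''.
\]
There are Lipschitz maps $\Phi_k$ whose gradients equal $\xi'$ on the layers of the first kind and $\xi''$ on the others. For these maps, $\dv(A_kD\Phi_k)=0$ in $O$, and $D\Phi_k\to\xi$, $A_kD\Phi_k\to A\xi$ weakly. Applying the div-curl lemma to both sides of $\langle A_kD\psi_k,D\Phi_k\rangle=\langle D\psi_k,A_kD\Phi_k\rangle$ gives $\langle Y,\xi\rangle=\langle D\psi,A\xi\rangle$ in $O$. This proves the claim.

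Step 2. Suppose that along a subsequence no $A_k$ is unstable. Take $z_0\in\Sigma(A)$ in the strip $\kappa/2<\re z<\gamma$. Let $\Gamma$ be a circle around $z_0$ which lies in this strip and does not meet $\Sigma(A)$. We show that the norms of $P_{A_k}(z)^{-1}:H^0_{\rm per}\to H^1_{\rm per}$ are bounded uniformly in $k$ and $z\in\Gamma$.

If not, then along a further subsequence there are $z_k\to z\in\Gamma$ and $\phi_k$ with $\|\phi_k\|_{H^1}=1$ and $P_{A_k}(z_k)\phi_k\to0$ in $H^0_{\rm per}$. By uniform ellipticity,
\[
\|\phi_k\|_{H^1}\le C\big(\|\phi_k\|_{H^0}+\|P_{A_k}(z_k)\phi_k\|_{H^0}\big).
\]
So a weak limit point $\phi$ of $\{\phi_k\}$ is nonzero. By Step 1, $P_A(z)\phi=0$, contrary to the choice of $\Gamma$.

The inverses $P_{A_k}(z)^{-1}$ are holomorphic in the strip. By the maximum principle they are uniformly bounded at $z_0$ as well. Applying Step 1 to $\phi_k=P_{A_k}(z_0)^{-1}g$, we find that the range of $P_A(z_0)$ contains every $g\in H^0_{\rm per}$. This range is closed, so $P_A(z_0)$ is onto. Being of index zero it is invertible, which contradicts $z_0\in\Sigma(A)$.
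\end{proof}

\subsection{Laminates}

Let $\LL_0$ be the set of the forms $\sigma'(\zeta)$ with $\zeta$ of rank one. Since $p\ne2$, it is invariant under multiplication by positive numbers. Let $\LL_{j+1}$ be the set of all laminates of pairs of elements of $\LL_j$. Taking $A'=A''$ in (\ref{eq4.3}) shows that $\LL_j\subset\LL_{j+1}$. Let $\GG$ be the set of positive definite forms which belong to the closure of $\bigcup_j\LL_j$. The laminate depends continuously on $A',A''$. Therefore $\GG$ is closed under lamination, as well as under multiplication by positive numbers.

For a unit vector $\tau\in\BR^2$ and $\nu\in\BR^n$ put
\[
W_{\tau,\nu}[\xi]=|\xi\nu|^2+(p-2)\langle\tau,\xi\nu\rangle^2.
\]
This nonnegative form describes conduction in the single direction $\nu$.

\begin{lemma}\label{lm4.2}
For $\varepsilon>0$, every form $\varepsilon|\xi|^2+W_{\tau,\nu}[\xi]+W_{\tau',\nu'}[\xi]$ belongs to $\GG$.
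\end{lemma}
\begin{proof}
Let $\WW$ be the set of nonnegative forms $W$ such that $B+W\in\GG$ for every $B\in\GG$. It is a closed convex cone. A positive definite $W\in\WW$ belongs to $\GG$, being the limit of $\delta B+W$ as $\delta\downarrow0$. For a nonnegative form $W$ and a unit vector $\omega$ put $W^\omega[\xi]=\min_yW[\xi+y\otimes\omega]$.

Let $A,B\in\GG$. The laminate of $A/t$ and $B$ with parameters $t,\omega$ is
\[
\min_y\big(A[\xi+(1-t)y\otimes\omega]+(1-t)B[\xi-ty\otimes\omega]\big).
\]
As $t\downarrow0$ the minimizers stay bounded, and this expression tends to $A^\omega[\xi]+B[\xi]$. Hence $A^\omega\in\WW$. If $W\in\WW$, then $(\delta B+W)^\omega\in\WW$, and these forms decrease to $W^\omega$ as $\delta\downarrow0$. So $W^\omega\in\WW$ too.

Now let $\nu,\omega_2,\dots,\omega_n$ be an orthonormal basis. By (\ref{eq2.2}),
\[
\sigma'(\tau\otimes\nu)[\xi]=W_{\tau,\nu}[\xi]+\sum_{i=2}^n|\xi\omega_i|^2.
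\]
The operation $W\mapsto W^{\omega_i}$ removes the term $|\xi\omega_i|^2$ and leaves the others unchanged. Therefore $W_{\tau,\nu}\in\WW$ for unit $\nu$, and by homogeneity for all $\nu$. Summing over $\tau$ and $\nu$ in orthonormal bases gives $p|\xi|^2\in\WW$. The lemma follows.
\end{proof}

\subsection{An unstable linearization}

The value of $\lambda$ enters the construction through the following computation.

\begin{lemma}\label{lm4.3}
There is an unstable field with values in $\GG$ which is continuous outside the set $\{x_1=x_2=0\}$.
\end{lemma}
\begin{proof}
In this proof we identify the target space $\BR^2$ with $\BC$. By (\ref{eq4.2}) we can fix $a$ with $\kappa/(1+\lambda)<a<\gamma$. Put $c=\sqrt{a(\kappa-a)}$. The function $a\mapsto a(\kappa-a)$ decreases on $(\kappa/2,\kappa)$, so by (\ref{eq2.4}),
\begin{equation}\label{eq4.4}
\frac{2c}\kappa<\frac{2\sqrt\lambda}{1+\lambda}=\frac{|p-2|}p.
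\end{equation}
Let $y_1=a+ic$ and $y_2=a-\kappa-ic$. Then $\langle y_1,y_2\rangle=-2c^2$ and $|y_1||y_2|=c\kappa$. For a unit vector $\tau$ put $H_\tau y=y+(p-2)\langle\tau,y\rangle\tau$. As $\tau$ runs over the circle, $\langle\tau,y_1\rangle\langle\tau,y_2\rangle$ takes both values $\frac12(\langle y_1,y_2\rangle\pm|y_1||y_2|)$. Hence we can choose $\tau$ so that $h=H_\tau y_1$ satisfies
\begin{equation}\label{eq4.5}
2\re\big(h(a-\kappa+ic)\big)=2\langle h,y_2\rangle=c\,(|p-2|\kappa-2pc).
\end{equation}
By (\ref{eq4.4}) this number is positive. We write it as $\varepsilon(c^2+n-1)$ with $\varepsilon>0$.

Let $x^\perp=(-x_2,x_1,0,\dots,0)$ and
\[
\psi(x)=\frac{x_1+ix_2}{|x|^{a+1}},\qquad\nu_\pm=\frac{-x\pm cx^\perp}{|x|},\qquad\tau_+=\tau\frac\psi{|\psi|},\qquad\tau_-=\bar\tau\frac\psi{|\psi|}.
\]
Define
\[
A(x)[\xi]=\varepsilon|\xi|^2+W_{\tau_+,\nu_+}[\xi]+W_{\tau_-,\nu_-}[\xi].
\]
This is a field, it is continuous outside $\{x_1=x_2=0\}$, and its values lie in $\GG$ by Lemma \ref{lm4.2}.

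We have $D\psi\,\nu_\pm=(a\pm ic)\psi/|x|$. Since $H_\tau$ is equivariant under rotations and reflections, $H_{\tau_\pm}((a\pm ic)\psi)=h_\pm\psi$, where $h_+=h$ and $h_-=\bar h$. Thus
\[
A\,D\psi=\varepsilon D\psi+|x|^{-2}\sum_\pm h_\pm\psi\otimes(-x\pm cx^\perp).
\]
The function $\psi$ is homogeneous of degree $-a$, and its restriction to the sphere is a spherical harmonic of degree one. Therefore
\begin{align*}
\dv\big(|x|^{\kappa+2-n}D\psi\big)&=-(c^2+n-1)|x|^{\kappa-n}\psi,\\
\dv\big(|x|^{\kappa-n}\psi\otimes(-x\pm cx^\perp)\big)&=(a-\kappa\pm ic)|x|^{\kappa-n}\psi.
\end{align*}
By (\ref{eq4.5}) and the definition of $\varepsilon$, $L_A\psi=0$. Hence $a\in\Sigma(A)$.
\end{proof}

Consider locally Lipschitz maps $U:\BR^n\setminus\{0\}\to\BR^2$ such that, for some $C\ge1$,
\begin{equation}\label{eq4.6}
U(x/e)=e^\gamma U(x),\qquad C^{-1}\le|x|^{\gamma+1}|DU(x)|\le C\quad\mbox{a.e.}
\end{equation}
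For such a map $A_U=\sigma'(|x|^{\gamma+1}DU)$ is a field. By (\ref{eq4.2}), $L_{A_U}\psi=\dv(\sigma'(DU)D\psi)$ is the linearization of $\Delta_p$ at $U$.

\begin{proposition}\label{pr4.4}
There is $U\in C^\infty(\BR^n\setminus\{0\};\BR^2)$ satisfying \mbox{\rm(\ref{eq4.6})} such that $A_U$ is unstable.
\end{proposition}
\begin{proof}
We apply Lemma \ref{lm4.1} finitely many times. Each time we fix one unstable term of the sequence before going on, so the ellipticity constants may change from one application to the next.

Step 1. The field of Lemma \ref{lm4.3} is the a.e.\ limit of a uniformly elliptic sequence of simple fields with values in $\bigcup_j\LL_j$. Hence, for some $j$, there is an unstable simple field with values in $\LL_j$. If $j\ge1$, then Lemma \ref{lm4.1}(ii) gives an unstable simple field with values in $\LL_{j-1}$. After $j$ steps we obtain an unstable simple field $A$ such that $A=\sigma'(y_i\otimes\nu_i)$ on $O_i$, where $y_i\ne0$ and $|\nu_i|=1$.

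Step 2. Put
\[
d_{i,k}(x)=\min\big\{\dist(x,\BR^n\setminus O_i),\ \dist(\langle x,\nu_i\rangle,k^{-1}\BZ)\big\},\qquad g_{i,k}=|x|^{-\gamma-1}d_{i,k}.
\]
Let $U^k=\sum_ig_{i,k}y_i$ on $\RR$, and extend $U^k$ by the first relation in (\ref{eq4.6}). The extension is locally Lipschitz because $U^k=0$ on $\partial\RR$. We have $0\le d_{i,k}\le1/k$ and $|\nabla d_{i,k}|=1$ a.e.\ on $O_i$. Moreover, for a.e.\ $x\in O_i$ and all large $k$, $\nabla d_{i,k}(x)=\pm\nu_i$. So for large $k$ the maps $U^k$ satisfy (\ref{eq4.6}) with a common constant. Since $\sigma'$ is even, $A_{U^k}\to A$ a.e. Fix $k$ such that $A_{U^k}$ is unstable, and write $g_i=g_{i,k}$.

Step 3. Let $Y(x)=|x|^{-\gamma-1}(x_1,x_2)$. The matrix $|x|^{\gamma+1}DY$ consists of two rows of the invertible matrix $I-(\gamma+1)\theta\otimes\theta$. By compactness of the sphere, its distance from the set of matrices of rank at most one is bounded below by some $c_0>0$. As $\delta\downarrow0$, $A_{U^k+\delta Y}\to A_{U^k}$ uniformly. Fix $\delta>0$ such that $A_{U^k+\delta Y}$ is unstable.

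Mollifying $(g_i-1/l)^+$ we find $g_i^l\in C_c^\infty(O_i)$ with uniformly bounded gradients such that $\nabla g_i^l\to\nabla g_i$ a.e.\ as $l\to\infty$. Let $U_l=\delta Y+\sum_ig_i^ly_i$ on $\RR$, extended as before. This map is smooth. At each point $DU_l-\delta DY$ has rank at most one, so $|x|^{\gamma+1}|DU_l|\ge c_0\delta$. Therefore the sequence $\{A_{U_l}\}$ is uniformly elliptic, and it converges a.e.\ to $A_{U^k+\delta Y}$. We take $U=U_l$ with $l$ large.
\end{proof}

\section{Nonuniqueness below the threshold}\label{sec5}

We keep the numbers $q,\gamma,\kappa$ of Section \ref{sec4} and the map $U$ of Proposition \ref{pr4.4}. We write $L=L_{A_U}$ and $P(z)=P_{A_U}(z)$. We fix $z_0\in\Sigma(A_U)$ such that $a:=\re z_0\in(\kappa/2,\gamma)$. The function $f_0=-\Delta_pU$ is smooth on $\BR^n\setminus\{0\}$, and $|f_0|\le C|x|^{-(p-1)\gamma-p}$. By (\ref{eq4.1}), $|f_0|^q$ is integrable near the origin.

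By $B_\rho$ we denote the open ball of radius $\rho$ centred at $0$. We fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$.

\begin{proposition}\label{pr5.1}
There are $s_0>0$ and maps $U_s=U+w_s\in C^2(B_1\setminus\{0\};\BR^2)$, $|s|<s_0$, such that
\begin{enumerate}
\item[\rm(i)] $|D^iw_s|\le C|x|^{-a-i}$ for $i=0,1,2$, and $|Dw_s|\le\frac12|DU|$,
\item[\rm(ii)] $-\Delta_pU_s=f_0$ in $B_1\setminus\{0\}$,
\item[\rm(iii)] if $s\ne s'$, then $V(DU_s)-V(DU_{s'})$ is not square integrable on any ball $B_\rho$, $\rho\le1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Step 1. Let $\psi_0=|x|^{-z_0}\phi_0$, with $\phi_0\ne0$ periodic, be a solution of $L\psi_0=0$. It is smooth by elliptic regularity, and it is not constant because $a>0$. Put
\[
I_j(w)=\int_{\{e^{-j-1}<|x|<e^{-j}\}}|x|^{\kappa+2-n}|Dw|^2\,dx.
\]
By scaling, $I_j(\psi_0)=I_0(\psi_0)e^{(2a-\kappa)j}$, and $I_0(\psi_0)>0$. Hence either the real or the imaginary part of $\psi_0$, which we call $\psi$, satisfies
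\begin{equation}\label{eq5.1}
\limsup_{j\to\infty}e^{-(2a-\kappa)j}I_j(\psi)>0.
\end{equation}
Also $L\psi=0$ and $|D^i\psi|\le C_i|x|^{-a-i}$ for all $i$.

Step 2. The set $\Sigma(A_U)$ is countable. So we can choose $b\in(2a-\gamma,a)$ such that $\Sigma(A_U)$ does not meet the line $\re z=b$. Let $\mathcal H^m$ be the space of functions on $\BR^n\setminus\{0\}$ with finite norm
\[
\|\phi\|_m^2=\sum_{i\le m}\int|x|^{2i}|D^i\phi|^2\frac{dx}{|x|^n}.
\]
In the coordinates $(\log|x|,x/|x|)$ this is the usual Sobolev space on the cylinder $\BR\times S^{n-1}$. Fix an integer $m>n/2$. We claim that the differential operator $P(b):\mathcal H^{m+2}\to\mathcal H^m$ is an isomorphism.

Indeed, consider the Floquet transform and its inverse,
\[
\hat\phi(t,x)=\sum_{j\in\BZ}|e^jx|^{it}\phi(e^jx),\qquad\phi(x)=\frac1{2\pi}\int_0^{2\pi}|x|^{-it}\hat\phi(t,x)\,dt.
\]
By Parseval's identity it is an isomorphism of $\mathcal H^k$ onto $L^2((0,2\pi);H^k_{\rm per})$ for every $k\ge0$. It carries $P(b)$ into multiplication by $P(b+it)$. By the choice of $b$ and elliptic regularity, the operators $P(b+it):H^{m+2}_{\rm per}\to H^m_{\rm per}$ are isomorphisms. They depend continuously on $t\in[0,2\pi]$, so their inverses are uniformly bounded. This proves the claim. Since $P(b)$ has real coefficients, from now on we work with real functions.

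Step 3. We look for $w_s$ in the form $w=s\psi+|x|^{-b}\phi$ with $\phi\in\mathcal H^{m+2}$. The function $Z=|x|^{\gamma+1}DU$ is smooth, periodic and nowhere zero. For $|\xi|<\min|Z|$ Taylor's formula gives
\[
\sigma(Z+\xi)-\sigma(Z)-\sigma'(Z)\xi=Q(x,\xi)[\xi,\xi],\qquad Q(x,\xi)=\int_0^1(1-t)\sigma''(Z(x)+t\xi)\,dt.
\]
Here $Q$ is smooth, and periodic in $x$. Put $\ell=(\gamma-b)/2>0$ and
\[
\Xi=\Xi(s,\phi)=\chi\,|x|^{\gamma+1-\ell}Dw=\chi\Big(s|x|^{\gamma+1-\ell}D\psi+|x|^\ell\big(|x|D\phi-b\phi\otimes\theta\big)\Big).
\]
Since $b>2a-\gamma$, we have $\gamma-\ell-a>0$. Therefore $(s,\phi)\mapsto\Xi$ and $(s,\phi)\mapsto|x|^\ell\Xi$ are bounded linear maps from $\BR\times\mathcal H^{m+2}$ to $\mathcal H^{m+1}$.

In $B_1\setminus\{0\}$ we have $|x|^{\gamma+1}Dw=|x|^\ell\Xi$. By the homogeneity of $\sigma$ and the identity $2\ell-(p-1)(\gamma+1)=\kappa+1-n-b$, it follows that there
\[
\Delta_p(U+w)-\Delta_pU=Lw+\dv\Big(|x|^{\kappa+1-n-b}Q(x,|x|^\ell\Xi)[\Xi,\Xi]\Big).
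\]
Since $Lw=-|x|^{\kappa-n-b}P(b)\phi$, assertion (ii) holds if
\begin{equation}\label{eq5.2}
P(b)\phi=|x|^{n-\kappa+b}\dv\Big(|x|^{\kappa+1-n-b}Q(x,|x|^\ell\Xi)[\Xi,\Xi]\Big).
\end{equation}
The operator $Y\mapsto|x|^{n-\kappa+b}\dv(|x|^{\kappa+1-n-b}Y)$ is bounded from $\mathcal H^{m+1}$ to $\mathcal H^m$. The space $\mathcal H^{m+1}$ is a Banach algebra embedded in $L^\infty$, on which composition with smooth functions is a smooth operation. Hence the right-hand side of (\ref{eq5.2}) is a $C^1$ map from a neighbourhood of $0$ in $\BR\times\mathcal H^{m+2}$ to $\mathcal H^m$. It vanishes at $0$ together with its derivative. By Step 2 and the implicit function theorem, for small $|s|$ equation (\ref{eq5.2}) has a solution $\phi_s$ with $\|\phi_s\|_{m+2}\le C|s|$.

Step 4. By the Sobolev embedding, $\phi_s\in C^2$ and $|x|^i|D^i\phi_s|\le C|s|$ for $i\le2$. As $b<a<\gamma$, we get (i) for small $|s|$. By (i), (\ref{eq2.1}) and (\ref{eq4.2}),
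\[
|V(DU_s)-V(DU_{s'})|^2\asymp|x|^{\kappa+2-n}|D(w_s-w_{s'})|^2.
\]
Furthermore, $I_j(w_s-w_{s'}-(s-s')\psi)\le Ce^{(2b-\kappa)j}$. Since $b<a$ and $2a>\kappa$, (\ref{eq5.1}) shows that the sequence $I_j(w_s-w_{s'})$ is unbounded if $s\ne s'$. This proves (iii).
\end{proof}

For $N>2$ we regard $U$, $U_s$ and $f_0$ as $\BR^N$-valued by adding zero components.

\begin{theorem}\label{th5.2}
Let $N\ge2$, $F=0$ and $1\le q<q_*$. Let $x_0\in\Omega$, and let $f:\Omega\to\BR^N$ be a measurable function which equals $f_0(\cdot-x_0)$ in some ball centred at $x_0$ and is bounded outside this ball. Then $f\in L^q$, and problem \mbox{\rm(\ref{eq1.1})} with $\mu=f\,dx$ has a family $v^s$, $|s|<s_0$, of pairwise distinct solutions. For each $s$ there are bounded functions $f_j$ such that $f_j\to f$ in $L^q$ and the weak solutions $v_j\in W^{1,p}_0$ of $-\Delta_pv_j=f_j$ satisfy $v_j\to v^s$ and $Dv_j\to Dv^s$ a.e.
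\end{theorem}
\begin{proof}
We may assume that $x_0=0$. Choose $\rho<1/2$ such that $\bar B_{2\rho}\subset\Omega$ and $f=f_0$ on $B_\rho$. Fix $s$.

Step 1. We remove the singularity of $U_s$ without creating zeros of the gradient. The map $\tilde U=(1-\chi(4x))U$ is smooth on $\BR^n$ and equals $U$ for $|x|\ge1/2$. The set $D\tilde U(\bar B_{1/2})$ has measure zero in $\BR^{2\times n}$. So there is an arbitrarily small matrix $\xi$ such that $-\xi$ is not in this set. For such a small $\xi$, the smooth map
\[
\hat U(x)=\tilde U(x)+\chi(2x)\,\xi x
\]
has nowhere vanishing gradient and equals $U$ for $|x|\ge1$. Put
\[
U_{s,j}(x)=e^{\gamma j}\hat U(e^jx)+\big(1-\chi(e^jx)\big)w_s(x),\qquad x\in B_1.
\]
Then $U_{s,j}\in C^2(B_1)$, and by (\ref{eq4.6}), $U_{s,j}=U_s$ for $|x|\ge2e^{-j}$. By Proposition \ref{pr5.1}(i) and the inequality $a<\gamma$, for large $j$ we have
\[
|DU_{s,j}|\asymp e^{(\gamma+1)j},\qquad|D^2U_{s,j}|\le Ce^{(\gamma+2)j}\qquad\mbox{on }B_{2e^{-j}}.
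\]
Hence $|\Delta_pU_{s,j}|\le Ce^{((p-1)\gamma+p)j}$ on this ball. Define $f_j=-\Delta_pU_{s,j}$ on $B_\rho$ and $f_j=f$ on $\Omega\setminus B_\rho$. These functions are bounded, and $f_j=f$ outside $B_{2e^{-j}}$. By (\ref{eq4.1}), $f_j\to f$ in $L^q$.

Let $v_j$ be the corresponding weak solutions. By Proposition \ref{pr2.5}, along a subsequence $v_j\to v^s$ and $Dv_j\to Dv^s$ a.e., where $v^s$ is a solution with datum $f$.

Step 2. We show that
\begin{equation}\label{eq5.3}
V(Dv^s)-V(DU_s)\in L^2(B_\rho).
\end{equation}
Let $\tilde v_j=\chi(x/\rho)U_{s,j}$, $h_j=v_j-\tilde v_j\in W^{1,p}_0$ and $K_j=\int_\Omega J(Dv_j,D\tilde v_j)\,dx$. Put $\chi_0(x)=\chi(2x/\rho)$ and $\Omega'=\Omega\setminus\bar B_{\rho/2}$. Since $-\Delta_p\tilde v_j=f_j$ in $B_\rho$, we may test this equation with $\chi_0h_j$. Testing the equation for $v_j$ with $h_j$ and subtracting, we get
\[
K_j=\int\langle f_j,(1-\chi_0)h_j\rangle\,dx-\int\big\langle\sigma(D\tilde v_j),D((1-\chi_0)h_j)\big\rangle\,dx.
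\]
Both integrands vanish outside $\Omega'$. On $\Omega'$ the functions $f_j$ and $D\tilde v_j$ are bounded and, for large $j$, do not depend on $j$. Extending $h_j$ by zero and integrating along rays, we have $\|h_j\|_{L^p(\Omega')}\le C\|Dh_j\|_{L^p(\Omega')}$. Thus $K_j\le C\|Dh_j\|_{L^p(\Omega')}$.

On the other hand, (\ref{eq2.1}) implies that $|\xi-\zeta|^p\le CJ(\xi,\zeta)+|\zeta|^p$. Hence $\|Dh_j\|_{L^p(\Omega')}^p\le C(K_j+1)$. Therefore $K_j\le C(K_j+1)^{1/p}$, and the sequence $\{K_j\}$ is bounded. Now (\ref{eq5.3}) follows from Fatou's lemma and (\ref{eq2.1}).

Step 3. If $v^s=v^{s'}$, then $V(DU_s)-V(DU_{s'})\in L^2(B_\rho)$ by (\ref{eq5.3}). By Proposition \ref{pr5.1}(iii), $s=s'$.
\end{proof}

\section{Applications}\label{sec6}

In this section $N\ge2$ and $F=0$. We first state the main result in a form which includes a criterion independent of any definition of a generalized solution.

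\begin{corollary}\label{cor6.1}
For $1\le q<\infty$ the following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] $q\ge q_*$.
\item[\rm(b)] Problem \mbox{\rm(\ref{eq1.1})} has exactly one solution for every datum in $L^q$.
\item[\rm(c)] Whenever bounded functions $f_j$ converge in $L^q$, the corresponding weak solutions converge in measure.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{th3.2} shows that (a) implies (b), and Proposition \ref{pr2.5} shows that (b) implies (c). If $q<q_*$, we interlace two sequences of data from Theorem \ref{th5.2} corresponding to different values of $s$. The resulting sequence violates (c).
\end{proof}

Thus for $q<q_*$ the operator $(-\Delta_p)^{-1}$ has no extension to $L^q$ which is continuous into the topology of convergence in measure. In particular, any class of solutions for $L^1$ data which contains the weak solutions and is closed under the convergence described in Theorem \ref{th5.2} fails to be a uniqueness class. By Remark \ref{rem2.2} and Vitali's theorem, this convergence includes $\sigma(Dv_j)\to\sigma(Dv^s)$ in $L^1$.

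\begin{corollary}
Let $1\le q<q_*$. The data for which \mbox{\rm(\ref{eq1.1})} has a continuum of solutions are dense in $L^q$. The data for which the solution is unique form a dense $G_\delta$ subset of $L^q$.
\end{corollary}
\begin{proof}
Replacing a bounded function by $f_0(\cdot-x_0)$ on a small ball changes it little in $L^q$. So the first assertion follows from Theorem \ref{th5.2}. For the second one, fix a metric for convergence in measure. Let $\mathcal F_k$ be the set of data having two solutions at distance at least $1/k$. By Proposition \ref{pr2.5}, $\mathcal F_k$ is closed in $L^q$. By Theorem \ref{th3.2}, $\bigcup_k\mathcal F_k$ contains no bounded function, so its complement is dense.
\end{proof}

\begin{remark}
The exponent $r_*$ in Theorem \ref{th3.2}, which does not depend on the dimension, is also optimal. If $0<r<r_*$, then $q=(p^*/r)'$ is less than $q_*$ by (\ref{eq3.1}), and $L^q\subset\MM_r$. So $\MM_r$ contains data with a continuum of solutions. Our results concern smooth measures only. They do not decide uniqueness for particular singular data, such as vector-valued Dirac masses.
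\end{remark}

\begin{example}
For $n=2$ and $p=5/4$ we have $\lambda=1/9$ and $q_*=26/23$, whereas the energy theory requires $q\ge10/7$. In general $q_*<1+\lambda/(p-1)$. For $p>2$ the ratio $\lambda/(p-1)$ is largest when $\sqrt{p-1}=1+\sqrt2$, and there it equals $(\sqrt2-1)^4<0.03$. Hence for every $2<p<n$ the $p$-Laplace system is uniquely solvable for all data in $L^{1.03}$, but not for all data in $L^1$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Betal} Ph. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre, J.L. V\'azquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 22 (1995) 241--273.

\bibitem{BBEZ} A. Bj\"orn, J. Bj\"orn, S. Eriksson-Bique, X. Zhou, Uniqueness and nonuniqueness of $p$-harmonic Green functions on weighted $\mathbf R^n$ and metric spaces, arXiv:2505.19074.

\bibitem{BGO} L. Boccardo, T. Gallou\"et, L. Orsina, Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996) 539--551.

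\bibitem{CD} A. Carbonaro, O. Dragi\v cevi\'c, Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients, J. Eur. Math. Soc. 22 (2020) 3175--3221.

\bibitem{CiM} A. Cialdea, V. Maz'ya, Semi-bounded Differential Operators, Contractive Semigroups and Beyond, Birkh\"auser, 2014.

\bibitem{CM} A. Cianchi, V. Maz'ya, Optimal second-order regularity for the $p$-Laplace system, J. Math. Pures Appl. 132 (2019) 41--78.

\bibitem{CT} M. Colombo, R. Tione, Non-classical solutions of the $p$-Laplace equation, arXiv:2201.07484.

\bibitem{Da} A. Dall'Aglio, Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations, Ann. Mat. Pura Appl. 170 (1996) 207--240.

\bibitem{DM} G. Dal Maso, On the integral representation of certain local functionals, Ricerche Mat. 32 (1983) 85--113.

\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina, A. Prignet, Renormalized solutions of elliptic equations with general measure data, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999) 741--808.

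\bibitem{DG} E. De Giorgi, Un esempio di estremali discontinue per un problema variazionale di tipo ellittico, Boll. Un. Mat. Ital. 1 (1968) 135--137.

\bibitem{DHM1} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, The $p$-harmonic system with measure-valued right hand side, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997) 353--364.

\bibitem{DHM2} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, Non-linear elliptic systems with measure-valued right hand side, Math. Z. 226 (1997) 545--574.

\bibitem{DHM3} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side, J. Reine Angew. Math. 520 (2000) 1--35.

\bibitem{Fa} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003) 889--909.

\bibitem{FR} M. Fuchs, J. Reuling, Non-linear elliptic systems involving measure data, Rend. Mat. Appl. 15 (1995) 311--319.

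\bibitem{GIS} L. Greco, T. Iwaniec, C. Sbordone, Inverting the $p$-harmonic operator, Manuscripta Math. 92 (1997) 249--258.

\bibitem{Kl} T. Klimsiak, Right Markov processes and systems of semilinear equations with measure data, Potential Anal. 44 (2016) 373--399.

\bibitem{Ku} P. Kuchment, Floquet Theory for Partial Differential Equations, Birkh\"auser, 1993.

\bibitem{KM} T. Kuusi, G. Mingione, Vectorial nonlinear potential theory, J. Eur. Math. Soc. 20 (2018) 929--1004.

\bibitem{MC} G.W. Milton, A.V. Cherkaev, Which elasticity tensors are realizable?, J. Eng. Mater. Technol. 117 (1995) 483--493.

\bibitem{PV} N.C. Phuc, I.E. Verbitsky, Uniqueness of entire solutions to quasilinear equations of $p$-Laplace type, arXiv:2208.13272.

\bibitem{Se} J. Serrin, Pathological solutions of elliptic differential equations, Ann. Scuola Norm. Sup. Pisa 18 (1964) 385--387.

\bibitem{St} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier 15 (1965) 189--258.

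\bibitem{Ta} L. Tartar, The General Theory of Homogenization, Springer, 2009.

\end{thebibliography}

\end{document}
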